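\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Eis}{\mathcal{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Sec}{\mathcal{S}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Symmetric-square $L$-functions over number fields]{Mean Lindel\"of estimates for symmetric-square $L$-functions and quantum variance over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Luo and Sarnak proved a mean Lindel\"of estimate for the second moment of Maass form symmetric-square $L$-functions over $\mathbb{Q}$, and the corresponding bound for the quantum variance of the modular surface. Over a field with complex places the Maass forms make up only a thin part of the spectrum. The same is true of Hilbert modular forms of parallel weight. We prove the mean Lindel\"of estimate for Maass forms over every number field, and for forms of parallel weight over every real quadratic field. By the same method we obtain the conjectured bound $O(T^{1+\epsilon})$ for the quantum variance of all compact arithmetic hyperbolic $3$-orbifolds attached to maximal orders.
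\end{abstract}

\keywords{$L$-functions, moments, Maass forms, quantum variance}
\subjclass[2020]{Primary: 11F66, 11F70, 11F27, 58J51}

\maketitle

\section{Introduction}

Let $u_j$ run over an orthonormal basis of Hecke--Maass cusp forms for $SL_2(\mathbb{Z})$, with eigenvalues $1/4+t_j^2$. We start from two estimates of Luo and Sarnak \cite{LS}.

\begin{thm}
For real $t$ and for smooth compactly supported $\Psi$ of mean zero,
\begin{equation}\label{LS1}
\sum_{t_j\le T}|L(\sym^2u_j,1/2+it)|^2\ll(1+|t|)^AT^{2+\epsilon},
\end{equation}
\begin{equation}\label{LS2}
\sum_{t_j\le T}|\langle\Psi u_j,u_j\rangle|^2\ll_\Psi T^{1+\epsilon}.
\end{equation}
\end{thm}

Khan and Young \cite{KY} and Balkanova and Frolenkov \cite{BF1} proved versions of \eqref{LS1} with $t_j$ in a short interval. Over a general number field short families cannot be avoided. A representation of $PGL_2(\C)$ has two parameters $t$ and $p$, and Maass forms have $p=0$. Over an imaginary quadratic field they therefore account for only about $T^3$ of the $T^4$ representations with parameters up to $T$. Forms of parallel weight over a real quadratic field are equally thin.

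For $\mathbb{Q}(i)$ the mean Lindel\"of estimate was introduced as a hypothesis by Koyama \cite{Koy}. The expected exponent for the second moment is $3$. The exponents $4$, $11/3$ and $7/2$ were obtained in \cite{BCCFL}, \cite{BF2} and \cite{Qi}. The hypothesis for Bianchi manifolds is the subject of a recent preprint of Li and Qi \cite{LQ}, and we claim no priority for the imaginary quadratic case of Theorem \ref{thm:main} below.

Now let $F$ be any number field. Fix a decomposition $F_\infty=E_1\times\dots\times E_r$ into \emph{blocks}. Each block is a real place, a complex place, or a pair of real places, and we put $d_i=\dim_\R E_i$. In a block of dimension two we write $z=z'+z''\jmath$ with $z',z''\in\R$, where $\jmath=\sqrt{-1}\in\C$ or $\jmath=(1,-1)\in\R^2$. In a block of dimension one, $z'=z$ and $z''=0$.

A cuspidal representation $\pi$ of $PGL_2(\A_F)$ has a Casimir eigenvalue $\Omega=(\Omega_i)\in F_\infty$. At a real place it is $-t^2$ for a Maass form of eigenvalue $1/4+t^2$, and $(k-1)^2/4$ for a form of weight $k$. At a complex place it is $(p+t\jmath)^2/4$ for the representation with parameters $(t,p)$. Here $t$ is normalized so that the Laplace eigenvalue is $1+t^2$ when $p=0$. Fix an ideal $\mathfrak{n}$. For $T_1,\dots,T_r\ge1$ let $\Pi(\TT)$ be the set of $\pi$ of conductor dividing $\mathfrak{n}$ such that
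\begin{equation}\label{family}
|\Omega_i'|\le T_i^2,\qquad|\Omega_i''|\le T_i\qquad(1\le i\le r).
\end{equation}
The Plancherel measure of this region is of order
$$Q=\prod_iT_i^{1+d_i}.$$

\begin{thm}\label{thm:main}
For every $\epsilon>0$ there is $A>0$ such that
\begin{equation}\label{main}
\sum_{\pi\in\Pi(\TT)}|L(\sym^2\pi,1/2+it)|^2\ll_{F,\mathfrak{n},\epsilon}(1+|t|)^AQ^{1+\epsilon}.
\end{equation}
\end{thm}

\begin{cor}
If $F$ has signature $(r_1,r_2)$, then the Hecke--Maass newforms $u$ of fixed level and trivial central character with all spectral parameters at most $T$ satisfy
$$\sum_u|L(\sym^2u,1/2+it)|^2\ll(1+|t|)^AT^{2r_1+3r_2+\epsilon}.$$
If $F$ is real quadratic and $H_k$ is the set of such newforms of weight $(k,k)$, then
$$\sum_{k\le T}\sum_{f\in H_k}|L(\sym^2f,1/2+it)|^2\ll(1+|t|)^AT^{3+\epsilon}.$$
\end{cor}

The proof does not use the quadratic large sieve, and for this reason it also applies to cuspidal observables. Suppose that $F$ has exactly one complex place. Let $D$ be a quaternion division algebra over $F$ ramified at all real places, and let $\OO_D$ be a maximal order. Put $G'=D^\times/F^\times$ and
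$$M=G'(F)\backslash G'(\A_F)/\mathcal{K}'_\infty\widehat{\OO}_D^\times,$$
where $\mathcal{K}'_\infty$ is maximal compact. Then $M$ is a finite union of compact hyperbolic $3$-orbifolds. Every commensurability class of compact arithmetic hyperbolic $3$-manifolds arises in this way. Give $M$ total mass one, and let $u_j$ be an orthonormal basis of Hecke--Maass forms with eigenvalues $1+t_j^2$.

\begin{thm}\label{thm:QV}
For every $\Psi\in C^\infty(M)$,
\begin{equation}\label{QV}
\sum_{|t_j|\le T}\Big|\int_M\Psi|u_j|^2-\int_M\Psi\Big|^2\ll_{M,\Psi,\epsilon}T^{1+\epsilon}.
\end{equation}
\end{thm}

The sum has about $T^3$ terms, so a typical term is $O(|t_j|^{-2+\epsilon})$. This is the rate of quantum ergodicity predicted by the Lindel\"of hypothesis, and \eqref{QV} is the three-dimensional analogue of \eqref{LS2}.

Both theorems are upper bounds and not asymptotic formulas. They do not imply subconvexity. For $F=\mathbb{Q}$ Theorem \ref{thm:main} only recovers \eqref{LS1}, so the problem of intervals of length one posed in \cite{KY} is not settled here.

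We describe the argument for a single block of dimension two. The Shimura integral \cite{Sh}, \cite{GJ} and Bessel's inequality bound the second moment by an integral $\int|\theta|^2|\Eis|^2$, where $\theta$ is a theta function and $\Eis$ is an Eisenstein series of half-integral weight. For Theorem \ref{thm:QV} a theta lift of $\Psi$ takes the place of $\Eis$. This reduction, and the application of Poisson summation to $|\theta|^2$, come from the work of Nelson \cite{N1}, \cite{N2}, \cite{N3}. The use of varying vectors in a fixed representation goes back to Bernstein and Reznikov \cite{BR}. Our vectors are anisotropic versions of the analytic newvectors of Jana and Nelson \cite{JN}. With this choice no asymptotic analysis of special functions is needed.

For these vectors $|\theta|^2$ is majorized by the number of lattice points in a flat box of volume one. After unfolding, the integral becomes the mean square of the Fourier coefficients of $\Eis$ with norm up to $X=T^4$ in a sector of angle $X^{-1/4}$. We need the bound $X^{3/4+\epsilon}$ for this sum, while the Rankin--Selberg method gives $X^{1+\epsilon}$.

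The main new step is to close this gap by an iteration. Let $d=[F:\mathbb{Q}]$. Either a unimodular lattice in $\R^{2d}$ or its dual has at most $d$ small successive minima, so shrinking the box by a factor $R$ costs only $R^d$. Unfolding against the smaller box gains $R^{3d/2}$. Consequently any bound $X^{3/4+\beta}$ improves itself to $X^{3/4+2\beta/3+\epsilon}$. The scheme resembles the recursion in Heath-Brown's proof of the quadratic large sieve \cite{HB}, but it uses only automorphy and positivity.

Section \ref{sec:prelim} fixes notation and contains the lattice point lemma. Section \ref{sec:whit} gives local estimates, and Section \ref{sec:sectors} carries out the iteration. Theorems \ref{thm:main} and \ref{thm:QV} are proved in Sections \ref{sec:proof1} and \ref{sec:proof2}.

\section{Notation and preliminaries}\label{sec:prelim}

The letter $c$ denotes a small positive constant. The letter $A$ denotes a large one, which may depend on $\epsilon$. Both may change from line to line. Let $\OO$ be the ring of integers of $F$, let $\A=\A_F$, and let $\psi$ be the character of $\A/F$ with $\psi_\infty(z)=\exp(2\pi i\Tr z)$. We write $|\cdot|$ for the module on $\A^\times$, on $F_\infty$ or on a block. Euclidean norms of vectors and $L^2$-norms of functions are written $\|\cdot\|$.

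Let $G=SL_2$, $[G]=G(F)\backslash G(\A)$ and
$$n(z)=\begin{pmatrix}1&z\\0&1\end{pmatrix},\quad
\bar n(z)=\begin{pmatrix}1&0\\z&1\end{pmatrix},\quad
a(y)=\begin{pmatrix}y&0\\0&y^{-1}\end{pmatrix},\quad
w=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
Let $P$ be the upper triangular subgroup and $\mathcal{K}$ the standard maximal compact subgroup. For $g=n(z)a(y)k$, adelically or in a block, put $H(g)=|y|$. Haar measure is proportional to $|y|^{-2}dz\,d^\times y\,dk$. We denote by $g_x$ a matrix with bottom row $x$ and put $H(x)=H(g_x)$. With a suitable normalization,
\begin{equation}\label{unfold}
\int_{[G]}h(g)\sum_{0\ne x\in F^2}\Phi(xg)\,dg=\int_{\A^2}\Phi(x)\int_{\A/F}h(n(z)g_x)\,dz\,dx.
\end{equation}

The metaplectic cover of $G(\A)$ splits over $G(F)$ and over the unipotent subgroups. We use the same letters for matrices and their lifts. The Weil representation on Schwartz functions on $\A$ satisfies
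$$\omega(n(z))\phi(\xi)=\psi(z\xi^2)\phi(\xi),\qquad\omega(a(y))\phi(\xi)=\gamma(y)|y|^{1/2}\phi(y\xi),$$
where $\gamma$ is unimodular and locally constant at the infinite places. Let $\theta_\phi(g)=\sum_{\xi\in F}\omega(g)\phi(\xi)$ and
$$\mathcal{A}_\phi(x_1,x_2)=\int\phi(\xi+x_1/2)\overline{\phi(\xi-x_1/2)}\,\psi(2x_2\xi)\,d\xi.$$
This is a matrix coefficient of the Heisenberg group, so $\mathcal{A}_{\omega(g)\phi}(x)=\mathcal{A}_\phi(xg)$. Poisson summation gives
\begin{equation}\label{theta2}
|\theta_\phi(g)|^2=\sum_{x\in F^2}\mathcal{A}_\phi(xg).
\end{equation}

Let $\mathcal{I}(s)$ be the space of smooth genuine functions with $f(n(z)a(y)g)=\gamma(y)|y|^{1+s}f(g)$. Let $\Eis=\sum_{\sigma\in P(F)\backslash G(F)}f(\sigma\,\cdot)$ be the Eisenstein series and $\Eis_m$ its $m$th Fourier coefficient. We use three facts from the general theory \cite{MW}, which includes covering groups. The series $\Eis$ is holomorphic on $\Re s=0$. Its constant term is $\Eis_0=f+M(s)f$, where $M(s):\mathcal{I}(s)\to\mathcal{I}(-s)$ is unitary on that line. Finally, integration of Eisenstein series over either half of that line is, up to a constant, an isometry into $L^2$.

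For an automorphic function $h$ with constant term $h_0$, define
$$h^\sharp(g)=\sum_{\sigma\in P(F)\backslash G(F)}h_0(\sigma g)\one_{H(\sigma g)>1},\qquad\Lambda h=h-h^\sharp.$$
By the product formula at most one $\sigma$ has $H(\sigma g)>1$.

Fix a smooth even function $\eta\ge0$, not identically zero and supported in $[-1,1]$. Let $K\ge1$. In a block of dimension two put
$$\Sec_K=\{z:|z'|\le1,\ |z''|\le1/K\},\qquad B_K=K^{1/2}(\jmath\Sec_K\times\Sec_K),$$
$$v_K(z)=K^{1/2}\eta(Kz')\eta(z'').$$
Note that $\Sec_K\Sec_K\subset2\Sec_K$ and that $\Tr z\ll1/K$ on $\jmath\Sec_K$. In a block of dimension one put $\Sec_K=[-1,1]$, $B_K=[-1,1]^2$ and $v_K(z)=K\eta(K^2z)$. For $\KK=(K_1,\dots,K_r)$ let $\Sec_\KK$ and $B_\KK$ be the products over the blocks, and let
$$\kappa=\prod_iK_i^{d_i-1},\qquad Y=\prod_iK_i^{2d_i}.$$
Then $\vol\Sec_\KK\asymp1/\kappa$ and $\vol B_\KK\asymp1$.

For a symmetric convex body $B\subset F_\infty^2$ let
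$$\nu_B(g)=\#\{x\in F^2:xg\in B\times\widehat{\OO}^2\}.$$

\begin{lem}\label{lem:lattice}
Let $\lambda,R\ge1$, and let $y\in F_\infty$ satisfy $|y|=1$. Then
\begin{equation}\label{doubling}
\nu_{\lambda B}\ll\lambda^{2d}\nu_B,
\end{equation}
\begin{equation}\label{shrink}
\nu_{yB_\KK}\ll R^d\big(\nu_{yB_\KK/R}+\nu_{y^{-1}B_\KK/R}\big).
\end{equation}
\end{lem}

\begin{proof}
By strong approximation we may assume that $g\in G(F_\infty)$. Then $\nu_B$ counts the points of the lattice $L=\OO^2g$ in $B$. If $\ell_1\le\dots\le\ell_{2d}$ are the successive minima, then $\nu_B\asymp\prod_i\max(1,1/\ell_i)$. This gives \eqref{doubling}.

Now let $B=yB_\KK$ and use the pairing $\Tr\det(x,\tilde x)$. In coordinates in which $B_\KK$ is the unit cube, this pairing does not depend on $\KK$. Hence the polar body of $B$ is comparable to $y^{-1}B_\KK$. The dual lattice is contained in a fixed rational multiple of $L$.

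By the theorems of Minkowski and Mahler \cite[Ch.~VIII]{Cas}, we have $\prod\ell_i\asymp1$, and the dual minima satisfy $\ell_i^*\ell_{2d+1-i}\asymp1$. It follows that the two counting functions are comparable. It also follows that $\ell_{d+1}\gg1$ or $\ell_{d+1}^*\gg1$. For the lattice with this property, shrinking the body by $R$ reduces the count by a factor $O(R^d)$. This proves \eqref{shrink}.
\end{proof}

\section{Estimates for Whittaker functions}\label{sec:whit}

In this section $E$ is a single block, $U\ge2$, and $s=it$ with $|t|\le U$. Let $f\in\mathcal{I}(s)$ be the local section with $f(\bar n(z))=v_K(z)$. Its Jacquet integral is
$$\W_m(g)=\int_Ef(wn(z)g)\psi(-mz)\,dz\qquad(m\in E^\times),$$
understood as a Fourier transform. A change of variables shows that
\begin{equation}\label{scaling}
|\W_m(n(z)a(y)g)|=|y|\,|\W_{my^2}(g)|.
\end{equation}
If $g$ has bottom row $(x_1,x_2)$, then up to a locally constant unimodular factor
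\begin{equation}\label{section}
f(g)=|x_2|^{-1-s}v_K(x_1/x_2).
\end{equation}

\begin{lem}\label{lem:lower}
Suppose that $\dim E=2$ or $K=1$. There is a subset of $B_K$ of measure $\gg U^{-\dim E}$ on which $|\W_m(g_x)|^2\gg K^{-3}$ for all $m\in cK^2\Sec_K$ and $|t|\le U$.
\end{lem}

\begin{proof}
If $\dim E=1$, read $\jmath=1$ below. Take
$$x_1\in K^{1/2}\jmath(\tfrac34+\tfrac18\Sec_K),\qquad x_2\in cU^{-1}K^{1/2}\Sec_K.$$
We may choose $g_x=a(y)\bar n(u)w^{-1}$ with $y=-1/x_1$ and $u=-x_2/x_1\in O(c/U)\jmath\Sec_K$. By \eqref{section},
$$f(wn(z)\bar n(u)w^{-1})=|1+uz|^{-1-s}v_K\big(-z/(1+uz)\big)$$
up to a constant. This function is supported in $2\jmath\Sec_K$ and its argument is $O(c)$. On its support $\Tr(my^2z)\ll c$, because $my^2\in O(c)K\Sec_K$. Hence its Fourier transform at $my^2$ is $\gg\int v_K\asymp K^{-1/2}$. Since $|y|\asymp1/K$, the claim follows from \eqref{scaling}.
\end{proof}

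Let $0\le\beta\le1/3$. For a function $h\ge0$ on $E^\times$, consider all majorants $h\le\sum_l\alpha_l\one_{z_l\Sec_{K_l}}$ with $\alpha_l\ge0$, $K_l\ge1$ and $z_l$ a square in $E^\times$. Define
$$\N_\beta(h)=\inf\sum_l\alpha_l(1+|z_l|)^\beta\big(|z_l|^{3/4}+|z_l|K_l^{1-\dim E}\big).$$
This functional is monotone and sublinear. By Cauchy's inequality, $h\mapsto\N_\beta(|h|^2)^{1/2}$ satisfies the triangle inequality. Let $\N_\beta(x)$ be the value of $\N_\beta$ on the function $m\mapsto\sup_{|t|\le U}|\W_m(g_x)|^2$.

\begin{lem}\label{lem:upper}
For $R\ge1$,
\begin{equation}\label{upper}
\int_{B_K/R}\N_\beta(x)\,dx\ll U^AK^\epsilon\big(K^{2\beta}R^{-3/2}\big)^{\dim E}.
\end{equation}
\end{lem}

\begin{proof}
Call a section \emph{elementary} if its restriction to $\bar n(E)$ has bounded support and bounded derivatives. For such a section and $k\in\mathcal{K}$, the integrand of the Jacquet integral is a symbol of size $\prod_v(1+|z_v|)^{-1}$. Each derivative costs at most a factor $U$. Integration by parts bounds the integral by
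$$U^A\prod_v|m_v|^{-\epsilon}(1+|m_v|)^{-2}.$$
We apply \eqref{scaling} and decompose dyadically. The Whittaker function of an elementary section at a point $g$ then has
\begin{equation}\label{packet}
\N_\beta\ll U^A\big(1+H(g)^{1/2}\big)\big(1+H(g)^{-2}\big)^\beta.
\end{equation}

If $\dim E=1$, then $f$ is the translate by $a(K)$ of an elementary section. Also $K^{-1}\ll H(xa(K))\ll|x_1|^{-1}$ on $B_K$. So \eqref{packet} gives \eqref{upper}.

Let $\dim E=2$. A partition of unity in $z''$ at scale $1/K$ gives
\begin{equation}\label{packets}
f=K^{-1/2}\sum_{l\ll K}f_l(\,\cdot\,g_l),\qquad g_l=\bar n(-l\jmath/K)a(K^{1/2}),
\end{equation}
with elementary $f_l$. For $x\in B_K/R$ we have $K^{-2}\ll H(xg_l)\ll|\zeta|^{-1}$, where $\zeta=K^{1/2}(x_1-l\jmath x_2/K)$. Here $\zeta'\ll1/R$ and $\zeta''\ll K/R$. Integrating over $\zeta$ and then over $x_2$, we obtain
\begin{equation}\label{heights}
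\sum_{l\ll K}\int_{B_K/R}H(xg_l)^{1/2}dx\ll R^{-3}\log(2K).
\end{equation}

Write $x=K^{1/2}\xi+K^{-1/2}\jmath\tilde\xi$, where $\xi$ and $\tilde\xi$ lie in the plane $\jmath\R\times\R$ and have length at most $2/R$. Put $\rho=\|\xi\|$ and $\Delta=2/(R\rho)\ge1$. We shall prove that
\begin{equation}\label{pointwise}
\N_\beta(x)\ll U^AK^{4\beta}\Big(\rho^{-1}+\sum_{l\ll K}H(xg_l)^{1/2}\Big).
\end{equation}
Since $\iint\rho^{-1}d\xi\,d\tilde\xi\ll R^{-3}$, this and \eqref{heights} imply \eqref{upper}.

If $\Delta>cK$, then $K\ll1/\rho$, and \eqref{pointwise} follows from \eqref{packet}, \eqref{packets} and Cauchy's inequality. Suppose that $\Delta\le cK$. Choose
$$k=\begin{pmatrix}\cos\vartheta&-\jmath^{-1}\sin\vartheta\\ \jmath\sin\vartheta&\cos\vartheta\end{pmatrix}\quad\text{with}\quad\xi=(0,\rho)k.$$
Then $xk^{-1}=K^{1/2}\rho\,\big((0,1)+O(\Delta/K)\big)$. So we may take $g_x=a(y)\bar n(u)k$ with $\|u\|\ll\Delta/K$ and $|y|^{-1}\asymp K\rho^2$.

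The bottom row of $wn(z)k$ is $(p_1,p_2)=(\cos\vartheta+z\jmath\sin\vartheta,\ z\cos\vartheta-\jmath^{-1}\sin\vartheta)$. A direct computation gives
\begin{equation}\label{mobius}
(p_1/p_2)'=\pm z'/|p_2|.
\end{equation}
On the support of $f$ the ratio $p_1/p_2$ is bounded. Hence at each place $v$ of $E$ we have $\|p_{2,v}\|\asymp1+\|z_v\|$, and moreover $z'\ll(1+\|z\|)^2/K$. Let $Z_0=cK/\Delta$. Using a smooth partition of unity in $z$, we split $f$ into a piece with $\|z\|\gg Z_0$ and dyadic pieces with $1+\|z\|\asymp Z\le Z_0$.

On the first piece $(p_1/p_2)''$ lies in an interval of length $O(\Delta/K)$, and the cutoff is smooth at scale $1/K$. This piece therefore has the form \eqref{packets} with only $O(\Delta)$ terms. Since $\Delta\ll1/\rho$, it satisfies \eqref{pointwise}.

On a dyadic piece $z'\ll cZ$, so all components of $p_2$ have size $Z$. By \eqref{section} and \eqref{mobius}, the value of the piece at $wn(z)k$ is
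$$V(z)=K^{1/2}Z^{-2}\,\Phi(Kz'/Z^2,\,z/Z),$$
where $\Phi$ has bounded support and derivatives of order $l$ that are $O(U^l)$. Its value at $wn(z)\bar n(u)k$ is, up to a constant,
$$V_u(z)=|1+uz|^{-1-s}V\big(z/(1+uz)\big).$$
Here $\|uz\|\ll c$. The difference $z/(1+uz)-z$ is $\Delta Z^2/K$ times a function of $z/Z$ with bounded derivatives. Thus the support of $V_u$ has measure $O(Z^3/K)$. Each derivative in $z'$ costs $UK/Z^2$, and each derivative in $z''$ costs $U\Delta/Z$.

It follows that the Fourier transform of $V_u$ is $O(ZK^{-1/2})$ and decays rapidly outside $UKZ^{-2}\Sec_{K/(Z\Delta)}$. We have $|y^{-2}KZ^{-2}|\asymp(K\rho/Z)^4$. By \eqref{scaling}, the value of $\N_\beta$ for this piece is
$$\ll U^AK^{4\beta}\frac{Z^2}{K^3\rho^4}\Big(\Big(\frac{K\rho}Z\Big)^3+\Big(\frac{K\rho}Z\Big)^4\frac{Z\Delta}K\Big)\ll\frac{U^AK^{4\beta}}{Z\rho}.$$
Summing the square roots over $Z$ proves \eqref{pointwise}.
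\end{proof}

\section{Fourier coefficients in thin sectors}\label{sec:sectors}

Let $S$ be the set of finite places dividing $2\mathfrak{n}$ or the different of $F$. We define $f=f_\KK\in\mathcal{I}(it)$ as follows. In the block $E_i$ it is the section of Section \ref{sec:whit} with parameter $K_i$. For $v\in S$, the function $f_v(\bar n(z))$ is the indicator of a fixed small ideal, chosen in Section \ref{sec:proof1}. At all other places $f_v$ is spherical.

Let $\Eis$ be the associated Eisenstein series. For $m\ne0$,
$$|\Eis_m(g)|=|C(m,g_{\mathrm{fin}},t)|\,|\W_m(g_\infty)|,$$
where $\W_m$ is the product over the blocks and $C$ does not depend on $\KK$. Put
$$b(m)=\int_{-U}^U\int_{\widehat{\OO}^2}|C(m,g_x,t)|^2dx\,dt.$$
This function is supported on the nonzero elements of a fixed fractional ideal. Further, let
$$I_0=\int_{-U}^U\int_{[G]}|\Lambda\Eis|^2,\qquad I(B)=\int_{-U}^U\int_{[G]}|\Lambda\Eis|^2\nu_B,\qquad I^*(\KK)=\sup_{|y|=1}I(yB_\KK),$$
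$$J(B)=\int_{-U}^U\int_{B\times\widehat{\OO}^2}\sum_{m\ne0}|\Eis_m(g_x)|^2dx\,dt.$$
Throughout this section $z$ denotes a square in $F_\infty^\times$, and $X=|z|$.

\begin{lem}\label{lem:IJ}
Let $B\subset\lambda yB_{\KK'}$, where $\lambda\ge1$, $|y|=1$ and $K_i'\le K_i$. Then
$$I(B)\ll I_0+J(B)+U\lambda^{2d}\log(2\lambda Y),\qquad J(B)\ll I(B)+U\lambda^{2d}\log(2\lambda Y).$$
\end{lem}

\begin{proof}
Let $\Phi$ be the indicator of $B\times\widehat{\OO}^2$, and unfold $I(B)-I_0$ by \eqref{unfold}. Where $H(x)>1$, the integrand agrees with that of $J(B)$. Elsewhere we use $\Lambda\Eis-(\Eis-\Eis_0)=\Eis_0-\Eis^\sharp$. So it is enough to bound the contributions of $|\Eis_0|^2$ and $|\Eis^\sharp|^2$ to the region $H(x)\le1$. By unitarity,
\begin{equation}\label{const}
|\Eis_0(a(u)k)|^2\le|u|^2\mu(k),\qquad\int_{\mathcal{K}}\mu(k)\,dk\ll1,
\end{equation}
where $\mu=2|f|^2+2|M(it)f|^2$.

There are $O(N)$ ideals of norm at most $N$. Hence for each $t$ the contribution of $|\Eis_0|^2$ is
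$$\ll\sup_k\int_{u\in\A^\times,\,|u|\ge1}\Phi((0,u)k)\,d^\times u\ll\sup_k\vol\{u\in F_\infty:(0,u)k\in B\}\ll\lambda^d.$$
To justify the last step in a block of dimension two, let $(e_1,e_2)$ be the bottom row of $k$. One of the three elements $e=e_2+l\jmath^{-1}e_1$ with $l\in\{0,1,2\}$ has $|e|\gg1$. If $(0,u)k\in B_K$, then $ue$ lies in $3K^{1/2}\Sec_K$, which has bounded area.

The contribution of $|\Eis^\sharp|^2$ is $\int_{[G]}|\Eis^\sharp|^2\sum_x\Phi(xg)$, the sum being over $x\ne0$ with $H(xg)\le1$. We unfold $|\Eis^\sharp|^2$. Only vectors with nonzero first coordinate remain, and we get
$$\ll\sup_k\int_{u\in\A^\times,\,|u|>1}\int_\A\Phi((u,\xi)k)\,d\xi\,|u|\,d^\times u.$$
The finite places give $\sum1/N\mathfrak{a}$ over ideals of norm at most $|u_\infty|\ll(\lambda Y)^d$. The infinite places give $\vol B\ll\lambda^{2d}$.
\end{proof}

\begin{lem}\label{lem:bI}
Suppose that $K_i=1$ in the blocks of dimension one and that $X\ge\kappa^4$. Then
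\begin{equation}\label{bI}
\sum_{m\in z\Sec_\KK}b(m)\ll U^d\,\frac X\kappa\,\big(I^*(\KK)+U\log(2X)\big).
\end{equation}
\end{lem}

\begin{proof}
Write $z=c\lambda^2y^2(K_1^2,\dots,K_r^2)$ with $|y|=1$ and $\lambda\ge1$ real. Then $\lambda^{2d}\asymp X/\kappa^4$. By Lemma \ref{lem:lower} and \eqref{scaling}, the sum is $\ll U^d\kappa^3J(\lambda yB_\KK)$. Now apply Lemma \ref{lem:IJ} and \eqref{doubling}.
\end{proof}

\begin{lem}\label{lem:base}
Let $\one=(1,\dots,1)$. Then
\begin{equation}\label{RS}
\sum_{m\in z\Sec_\one}b(m)\ll U^AX\log(2+X),
\end{equation}
and for every $\KK$,
\begin{equation}\label{norm}
I_0\ll U^AY^\epsilon.
\end{equation}
\end{lem}

\begin{proof}
First take $\KK=\one$, and let $\mathcal{D}$ lie in the enveloping algebra. We apply Sobolev's inequality to wave packets of Eisenstein series and use duality in $t$. On a Siegel set this gives
$$\int_{-U}^U|\mathcal{D}\Eis(g)|^2dt\ll U^{A_0+2\deg\mathcal{D}}H(g)^{A_0},$$
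with $A_0$ depending only on $F$. Integration by parts in the unipotent variable shows that $\Eis-\Eis_0$ decays faster than any power of $H(g)$, at the cost of a power of $U$. By the unit theorem, $\nu_{yB_\one}(g)\ll H(g)^{A_0}$ uniformly for $|y|=1$. Therefore $I^*(\one)\ll U^A$, and \eqref{bI} gives \eqref{RS} for $X\ge1$. For $c\le X<1$ we enlarge $z$, and for $X<c$ the sum is empty.

By Minkowski's theorem $\nu_{B_0}\ge2$ for a fixed dilate $B_0$ of $B_\one$. So $I_0\le I(B_0)-I_0$, and the proof of Lemma \ref{lem:IJ} gives $I_0\ll J(B_0)+U\log(2Y)$. Plancherel's theorem for $f$ and its first derivatives, followed by H\"older's inequality, yields
$$\int_{\mathcal{K}}\int_{F_\infty}|\W_u(k)|^2(1+\|u\|)^\epsilon\,du\,dk\ll(UY)^\epsilon.$$
By \eqref{scaling},
$$\int_{B_0}|\W_m(g_x)|^2dx\ll\int_{\mathcal{K}}\int_{|y_v|\gg1}|\W_{my^2}(k)|^2d^\times y\,dk\ll\frac{(UY)^\epsilon}{|m_\infty|(1+\|m\|)^\epsilon}.$$
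We sum this against $b(m)$ in dyadic ranges at each place, using \eqref{RS}. There are $O((1+l)^d)$ nonempty ranges with $1+\|m\|\asymp2^l$, so the sum converges and \eqref{norm} follows.
\end{proof}

\begin{prop}\label{prop:sector}
For all $\KK$ and $z$,
$$I^*(\KK)\ll U^AY^\epsilon,\qquad\sum_{m\in z\Sec_\KK}b(m)\ll U^A(1+X)^\epsilon\big(X^{3/4}+X/\kappa\big).$$
\end{prop}

\begin{proof}
Call $\beta\in(0,1/3]$ \emph{admissible} if there is $A$ such that
\begin{equation}\label{hyp}
\sum_{m\in z\Sec_\KK}b(m)\ll U^A(1+X)^\beta\big(X^{3/4}+X/\kappa\big)
\end{equation}
for all $U$, $z$ and $\KK$. By \eqref{RS}, the value $1/3$ is admissible.

Let $\beta$ be admissible. By the definition of $\N_\beta$, for any functions $h_i\ge0$ and any $|y|=1$,
$$\sum_mb(m)\prod_ih_i(m_iy_i^{-2})\ll U^A\prod_i\N_\beta(h_i).$$
Thus Lemma \ref{lem:upper} and \eqref{scaling} give $J(yB_\KK/R)\ll U^AY^{\beta+\epsilon}R^{-3d/2}$. By \eqref{shrink}, Lemma \ref{lem:IJ} and \eqref{norm},
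$$I^*(\KK)\ll U^AY^\epsilon R^d\big(1+Y^\beta R^{-3d/2}\big).$$
The choice $R^{3d/2}=Y^\beta$ yields
\begin{equation}\label{improve}
I^*(\KK)\ll U^AY^{2\beta/3+\epsilon}.
\end{equation}

We claim that \eqref{hyp} now holds with the exponent $2\beta/3+\epsilon$. We may assume that $K_i=1$ in the blocks of dimension one, so that $Y=\kappa^4$. If $X\ge\kappa^4$, we insert \eqref{improve} into \eqref{bI}. If $1\le X<\kappa^4$, we first decrease the $K_i$ until $\kappa^4=X$, which only enlarges the sum. If $X<1$, we use \eqref{RS}. This proves the claim.

After finitely many steps, any given $\beta\in(0,1/3]$ is seen to be admissible. Together with \eqref{improve} this proves the proposition.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof1}

\subsection{Choice of vectors}
Fix $s=it$ with $|t|\le U$. Define $\phi=\otimes\phi_v$ by $\phi_v=\one_{\OO_v}$ at the finite places. In a block with parameter $T=T_i$ put
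$$\phi(y)=T^{1/2}\eta(4(y'-1))\eta(4Ty'')\qquad\text{or}\qquad\phi(y)=\eta(4(y-1)),$$
according as the dimension is two or one.

For $\pi\in\Pi(\TT)$ we specify $\varphi_\pi\in\pi$ by its Whittaker function $W$ in the Kirillov model. At infinity, $W$ is supported on the squares of the elements of the support of $\phi$, and there $W(y^2)=\phi(y)|y|^{-s}$. For $v\in S$ we take $W_v=\one_{\OO_v^\times}$. At the remaining places $W_v$ is the normalized spherical vector.

For $v\in S$ the vector $W_v$ is a linear combination of at most three bounded diagonal translates of the newvector. So it is fixed by an open subgroup that does not depend on $\pi$. We choose the ideal in the definition of $f_v$ so small that $\bar n(z)$ fixes $W_v$ and $\phi_v$ whenever $z$ lies in it.

By the Rankin--Selberg formula \cite[Lemma 2.2.3]{MV} and by \cite{Li}, the squared norm of $\varphi_\pi$ on $PGL_2(F)\backslash PGL_2(\A)$ is $\ll L(\sym^2\pi,1)\ll Q^\epsilon$. At a fixed level, the quotient for $SL_2$ is a finite cover of a component of the quotient for $PGL_2$. By duality we get Bessel's inequality in the form
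\begin{equation}\label{Bessel}
\sum_{\pi\in\Pi(\TT)}\Big|\int_{[G]}\varphi_\pi h\Big|^2\ll Q^\epsilon\|h\|^2\qquad(h\in L^2([G])).
\end{equation}

Let $\delta=cU^{-2}(UQ)^{-\epsilon}$. Let $\tau\in F_\infty$ equal $(T_i/\delta)^{1/2}$ in the blocks of dimension two and $\delta^{-1/2}$ in the others. With $\Eis$ attached to $f_\TT$, put
$$\mathcal{Z}(\pi)=\int_{[G]}\varphi_\pi(g)\overline{\theta_\phi(g)}\,\Eis(ga(\tau))\,dg.$$

\begin{lem}\label{lem:period}
For $\pi\in\Pi(\TT)$,
$$|\mathcal{Z}(\pi)|^2\gg\frac{\delta^d}Q\,\Big|\frac{L(\sym^2\pi,1/2+it)}{\zeta_F(1+2it)}\Big|^2.$$
\end{lem}

\begin{proof}
Unfolding the Eisenstein series turns $\mathcal{Z}(\pi)$ into the integral of
$$W(g)\,\overline{\omega(g)\phi(1)}\,f_\TT(ga(\tau))$$
over $n(\A)\backslash G(\A)$. This is an Euler product, which we continue analytically with $W$ held fixed. At a prime $\mathfrak{p}\notin S$ the local factor is
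$$\sum_{l\ge0}\frac{\lambda_\pi(\mathfrak{p}^{2l})}{N\mathfrak{p}^{l(1/2+s)}}=\frac{L_\mathfrak{p}(\sym^2\pi,1/2+s)}{\zeta_\mathfrak{p}(1+2s)}.$$
At $v\in S$ it is a nonzero constant. The missing Euler factors are $\asymp1$, by the bound $7/64$ towards the Ramanujan conjecture \cite{BB}.

In a block with parameter $T$, the local factor is a constant multiple of
$$|\tau|^{1+s}\int_Ev_T(\tau^2z)\,\ell\big(\pi(\bar n(z))W,\omega(\bar n(z))\phi\big)\,dz,$$
where
$$\ell(W,\phi)=\int_{E^\times}W(y^2)\overline{\phi(y)}|y|^{s-1/2}d^\times y.$$
We have $\ell(W,\phi)\asymp1$ and $(|\tau|^{-1}\int v_T)^2\asymp\delta^{\dim E}T^{-1-\dim E}$. So it suffices to show that $\ell$ changes by $O(c)$ on the support of the integrand.

Let $\dim E=2$, $z\in T^{-1}\jmath\Sec_T$ and $\partial=\frac12(\partial_{y'}+\jmath^{-1}\partial_{y''})$. By the Casimir equation, the generator of $u\mapsto\bar n(uz)$ acts in the Kirillov model by
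$$\mathcal{D}_1=\frac1{2\pi i}\Tr\Big(\frac zy\big(\Omega-(y\partial-\tfrac12)^2\big)\Big).$$
In the Weil representation it acts by a constant multiple $\mathcal{D}_2$ of $\Tr(z\partial^2)$.

Call a differential operator \emph{tame} if, in the coordinates $(y',Ty'')$, its coefficients have bounded derivatives on the supports of $W$ and $\phi$. The operators $\mathcal{D}'+T^{-1}\jmath\mathcal{D}''$ with $\mathcal{D}',\mathcal{D}''$ tame form a ring. This ring contains $y^{\pm1}$, $T^{-1}\jmath$, $T^{-1}\jmath\partial$ and $T\jmath^{-1}z$. By \eqref{family} it also contains $T^{-2}\Omega$. Hence $\mathcal{D}_1$ and $\mathcal{D}_2$ have the form
$$\Tr\big(T\jmath(\mathcal{D}'+T^{-1}\jmath\mathcal{D}'')\big)=\pm2\mathcal{D}'',$$
and so they are tame. If $\dim E=1$ and $|z|\le T^{-2}$, the same conclusion is immediate.

Put $L(u)=\ell(\pi(\bar n(uz))W,\omega(\bar n(uz))\phi)$. Tameness gives $L^{(l)}(0)\ll_lU^{2l}$. By \cite[Proposition 3.2.3]{MV} and \cite{BB}, every smooth vector in the Kirillov model is bounded by a fixed Sobolev norm times $\prod_v\min(|y_v|^{1/3},|y_v|^{-1})$. So $\ell$ is bounded by fixed Sobolev norms of its arguments. Therefore $L^{(l)}(u)\ll_lU^{2l}(UQ)^{A_0}$ for $|u|\le1$, with $A_0$ independent of $l$. Taylor's formula of order greater than $A_0/\epsilon$ now gives $L(u)=L(0)+O(c)$ for $|u|\le\delta$, as required.
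\end{proof}

\subsection{The moment on average over $t$}
Let $\phi_1=\omega(a(\tau)^{-1})\phi$ and $\theta=\theta_{\phi_1}$. After a translation, $\mathcal{Z}(\pi)$ is the integral of a translate of $\varphi_\pi$ against
$$\bar\theta\Eis=\bar\theta\,\Lambda\Eis+\overline{\Lambda\theta}\,\Eis^\sharp+\overline{\theta^\sharp}\,\Eis^\sharp.$$
The last term is orthogonal to cusp forms.

For the middle term, unfolding and \eqref{const} give
$$\|\overline{\Lambda\theta}\,\Eis^\sharp\|^2\ll\sup_k\int_{y\in\A^\times,\,|y|>1}|\omega(k)\phi_1(y)|^2|y|\,d^\times y.$$
The finite places contribute $O(\log(2+|y_\infty|))$. The function $\omega(k)\phi_1$ has bounded norm, and its Schwartz seminorms are polynomial in $UQ$. So the right-hand side is $O(\log(UQ))$.

In a block of dimension two, $\mathcal{A}_\phi$ is bounded and decays rapidly outside $\Sec_T\times T\jmath\Sec_T$. Hence $\mathcal{A}_{\phi_1}$ decays rapidly outside $\delta^{-1/2}yB_\TT$, where $y_i=\jmath$ in the blocks of dimension two and $y_i=1$ in the others. By \eqref{theta2} and \eqref{doubling},
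$$|\theta|^2\ll\delta^{-d}\nu_{yB_\TT}.$$
Consequently $\int_{-U}^U\|\bar\theta\,\Lambda\Eis\|^2dt\ll\delta^{-d}I^*(\TT)$.

Put $\mathcal{M}(s)=\sum_{\pi\in\Pi(\TT)}|L(\sym^2\pi,1/2+s)|^2$. The function $t\zeta_F(1+2it)$ grows at most polynomially. So \eqref{Bessel}, Lemma \ref{lem:period} and Proposition \ref{prop:sector} give
\begin{equation}\label{average}
\int_{-U}^Ut^2\mathcal{M}(it)\,dt\ll U^AQ^{1+\epsilon}.
\end{equation}

\subsection{Removing the average}
The functions $L(\sym^2\pi,s)$ are entire and satisfy the usual functional equation \cite{GJ}. Apply Cauchy's formula in the half-plane $\Re s\ge0$ to
$$s(1+s)^{-N}L(\sym^2\pi,1/2+s)$$
with $N$ large. By Cauchy's inequality and \eqref{average}, we get $\mathcal{M}(\epsilon+it)\ll(1+|t|)^AQ^{1+\epsilon}$. The functional equation gives the same bound on $\Re s=-\epsilon$, up to a factor $Q^{O(\epsilon)}$. The Phragm\'en--Lindel\"of principle, applied to the vector of all the $L$-functions, now proves \eqref{main}.\qed

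\section{Proof of Theorem \ref{thm:QV}}\label{sec:proof2}

Let $\Psi$ be a Laplace eigenfunction of mean zero and norm one, with eigenvalue $\lambda_\Psi\le U^2$. Put $\mu_j=\int\Psi|u_j|^2$. It suffices to show that
\begin{equation}\label{QVgoal}
\sum_{|t_j|\le T}|\mu_j|^2\ll U^AT^{1+\epsilon},
\end{equation}
since the general case follows by spectral expansion and Minkowski's inequality. We take each place as a separate block, with parameter $K$ at the complex place and $1$ at the real places.

Let $q$ be the reduced norm, and write $D=F\oplus D^0$ with $D^0$ the trace zero part. The Weil representation of $(D,q)$ is $\omega_4=\omega\otimes\omega_3$. At each infinite place we identify $D_v$ with the Hamilton quaternions over $F_v$, so that $q$ is a sum of four squares. Let $\phi_K$ be the function on $F_\infty$ with factors $\exp(-2\pi\xi^2)$ at the real places and
$$\exp\big(-2\pi(\xi'^2/K+K\xi''^2)\big)$$
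at the complex place. Put
$$\Theta(g)=\int_{G'(F)\backslash G'(\A)}\Psi(h)\sum_{\xi\in D}\omega_4(g)\big(\phi_K^{\otimes4}\otimes\one_{\widehat{\OO}_D}\big)(h^{-1}\xi h)\,dh.$$

\subsection{An upper bound for $\|\Theta\|$}
The function $\one_{\widehat{\OO}_D}$ is a finite sum of tensors $\phi_{\mathrm{fin}}\otimes\Phi_{\mathrm{fin}}$. So $\Theta$ is a finite sum of products $K^{-1}\theta\mathcal{F}$, where $\theta=\theta_{\phi_K\otimes\phi_{\mathrm{fin}}}$ and
$$\mathcal{F}(g)=K\int\Psi(h)\sum_{\xi\in D^0}\omega_3(g)\big(\phi_K^{\otimes3}\otimes\Phi_{\mathrm{fin}}\big)(h^{-1}\xi h)\,dh.$$
Since $q$ is anisotropic and $\int\Psi=0$, the function $\mathcal{F}$ is cuspidal.

Define $I_0$, $I$, $I^*$ and $J$ with $\mathcal{F}$ in place of $\Eis$ and without the integral over $t$. Then $I(B)=I_0+J(B)$ by \eqref{unfold}, and trivially $I^*(K)\ll K^A$. We claim that
\begin{equation}\label{cuspI}
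I^*(K)\ll U^AK^\epsilon.
\end{equation}
By \eqref{theta2} we have $|\theta|^2\ll\nu_{yB_\KK}$, with $y=\jmath$ at the complex place and $y=1$ at the real places. So the claim implies
\begin{equation}\label{Thetaupper}
\|\Theta\|^2\ll U^AK^{-2+\epsilon}.
\end{equation}
To prove \eqref{cuspI} we supply the inputs needed in the proof of Proposition \ref{prop:sector}.

\emph{Fourier coefficients.} For $m\ne0$, the vectors $\xi\in D^0$ with $q(\xi)=m$ form at most one $G'(F)$-orbit, and the stabilizer is a torus. The integral of $\Psi$ over this torus is a Laplace eigenfunction on hyperbolic space that depends only on the distance $\varrho$ to the axis of $\xi$. It is therefore a multiple of the regular solution of
$$p''+2\coth(2\varrho)p'+\lambda_\Psi p=0,\qquad p(0)=1.$$
The energy $p'^2+\lambda_\Psi p^2$ does not increase, so $|p|\le1$ and $|p'|\le U$.

We obtain $|\mathcal{F}_m(g)|=|C(m,g_{\mathrm{fin}})|\,|\W_m(g_\infty)|$, where $C$ is independent of $K$ and vanishes unless $m$ is positive at the real places. At a real place $|\W_m(a(y)k)|=|y|(my^2)^{1/4}e^{-2\pi my^2}$. At the complex place
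$$\W_m(g)=\frac K{\|m\|^{1/2}}\int_{\C^3}\omega_3(g)\phi_K^{\otimes3}(\xi)\,p(\varrho(\xi))\,\delta_0(q(\xi)-m)\,d\xi.$$
Here $\varrho(\xi)$ is the distance from the base point to the axis of $\xi$, and $\delta_0$ is the Dirac measure. These functions satisfy \eqref{scaling}. We define $b(m)$ as before.

\emph{The estimate \eqref{upper}.} At the real places \eqref{packet} holds, so only the complex place needs attention. The Fourier transform of $|\omega(g_x)\phi_K|^2$ is $u\mapsto\mathcal{A}_{\phi_K}(ux)$, and $\mathcal{A}_{\phi_K}$ is a Gaussian adapted to $\jmath B_K$. After a rotation, $|\omega(g_x)\phi_K|$ is thus a Gaussian of height $\asymp(\alpha_1\alpha_2)^{-1/2}$, with widths $\alpha_1\ge\alpha_2$ in $\xi'$ and $\xi''$. The widths are comparable to the maximum and the minimum over $\|u\|=1$ of the norm of $ux$ defined by $B_K$. For $x\in B_K/R$ this gives
$$\alpha_1\asymp K^{1/2}\|x\|\ll K,\qquad\alpha_2\ll1/R,\qquad\alpha_1/\alpha_2\ll K.$$

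For $\xi=\xi'+\jmath\xi''\in\C^3$ we have $q(\xi)=\|\xi'\|^2-\|\xi''\|^2+2\jmath\,\xi'\cdot\xi''$. For fixed $\xi''$, the integral of $\delta_0(q(\xi)-m)$ over $\xi'$ is $O(1/\|\xi''\|)$. Hence
$$|\W_m(g_x)|^2\ll K^2\alpha_2\alpha_1^{-3}\|m\|^{-1},$$
with exponential decay outside a rotation of $\alpha_1^2\Sec_{\alpha_1/\alpha_2}$. The part of this set with $\|m\|\asymp N$ has $\N_0\ll N^{3/2}+N\min(N,\alpha_1\alpha_2)$. Summing over dyadic $N\ll\alpha_1^2$, we get
$$\N_\beta(x)\ll K^{2+4\beta}\alpha_2\alpha_1^{-2}\log(2K)\ll K^{1+4\beta}R^{-1}\|x\|^{-2}\log(2K).$$
Since $\int_{B_K/R}K\|x\|^{-2}dx\ll R^{-2}\log(2K)$, the estimate \eqref{upper} follows.

\emph{A substitute for \eqref{bI}.} Let $K\ge U/c$. Take $g_x=a(y)\bar n(u)$ with $y^{-1}\in K^{1/2}(\frac12+c\Sec_K)$ and $u\in c\jmath\Sec_K$. These $x$ fill a subset of $B_K$ of measure $\gg1$.

In the coordinates $\zeta_1=K^{-1/2}\xi'$ and $\zeta_2=K^{1/2}\xi''$, the function $\omega_3(\bar n(u))\phi_K^{\otimes3}$ is a complex Gaussian whose matrix is within $O(c)$ of the standard one. For $my^2\in K(1+O(c)\Sec_K)$ the domain of integration is
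$$\|\zeta_1\|^2-\|\zeta_2\|^2/K^2=1+O(c),\qquad\zeta_1\cdot\zeta_2=O(c).$$
On it $p(\varrho)=1+O(c(1+\|\zeta_2\|))$. So the integral is $K^{-1}$ times a number close to a positive constant. It follows that $|\W_m(g_x)|^2\gg K^{-3}$ for $m\in\frac14K^2(1+c\Sec_K)$.

The real factors are $\gg1$ when $m$ and $y$ are of size one. Arguing as in Lemma \ref{lem:bI}, we obtain for every square $z$ and $X=|z|$
\begin{equation}\label{cell}
\sum_{m\in z(1+c\Sec_\KK)}b(m)\ll(K^3+X/K)\,I^*(K)\qquad(K\ge U/c).
\end{equation}

For arbitrary $K\ge1$, the set $z(1+c\Sec_\KK)$ is covered by $O(U)$ sets of the same kind with parameter $\max(U/c,\min(K,X^{1/4}))$. So a bound $I^*(K)\ll U^AK^{4\beta}$ implies \eqref{hyp} for these sets. It then implies \eqref{hyp} for $z\Sec_\KK$, by dyadic decomposition at each place. Indeed, the shell at relative radius $2^{-l}$ at the complex place is covered by $O(1)$ sets with parameter $\max(1,2^{-l}K)$, and the resulting series are geometric.

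For $K=1$ only the parameter $U/c$ occurs, so the trivial bound for $I^*$ gives
\begin{equation}\label{RScusp}
\sum_{m\in z\Sec_\one}b(m)\ll U^AX.
\end{equation}

\emph{The estimate \eqref{norm}.} By Minkowski's theorem, $I_0\le J(\lambda_0yB_\KK)$ for a fixed $\lambda_0$ and every rotation $y$ of the complex place. We average over $y$. The average over rotations of the indicator of $z\Sec_{K'}\subset\C$ is supported on $\|m\|\ll\|z\|$, and is $O(\min(1,\|z\|/(K'\|m\|)))$. By \eqref{RScusp}, each averaged term of a majorant contributes $O(U^AX/K')$. So \eqref{upper} with $\beta=0$ gives $I_0\ll U^AK^\epsilon$.

The iteration in the proof of Proposition \ref{prop:sector} now applies and proves \eqref{cuspI}.

\subsection{A lower bound for $\|\Theta\|$}
The elements of $F^\times$ with even valuation at all finite places form finitely many square classes. So we can fix an ideal $\mathfrak{f}$, divisible by the primes ramified in $D$, with two properties. First, any such element that is a square at all $v\mid\mathfrak{f}$ is a global square. Second, every $m\equiv1\pmod{\mathfrak{f}}$ is a square at all $v\mid\mathfrak{f}$.

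At the places $v\mid\mathfrak{f}$ we replace $\OO_{D,v}^\times$ by its subgroup of elements of square norm, and we extend $(u_j)$ to a Hecke basis for this smaller group. Each automorphic representation $\pi_j$ still contributes only one $u_j$. Indeed, at $v\mid\mathfrak{f}$ it is either a character or the twist of an unramified representation by a character whose restriction to the units is unique.

Let $m\in\OO$ be positive at the real places, with $m\equiv1\pmod{\mathfrak{f}}$. By the choice of $\mathfrak{f}$, every element of $G'(F)$ occurring in the kernel of the $m$th Hecke operator has exactly two representatives of reduced norm $m$. The pre-trace formula therefore gives
\begin{equation}\label{pretrace}
|\Theta_m(a(y))|=C_0\,|y|\,\Big|\sum_j\mu_j\lambda_j(m)h_j(my^2)\Big|\qquad(y\in F_\infty^\times).
\end{equation}
Here $C_0>0$ is fixed and $\lambda_j(m)$ is the normalized Hecke eigenvalue. The number $|z|^{-1/2}h_j(z)$ is the spherical transform at $t_j$ of the function $\xi\mapsto\phi_K^{\otimes4}(\sqrt z\,\xi)$ on the elements of norm one. This function is bi-invariant under the maximal compact subgroup. One-dimensional $\pi_j$ do not contribute, since they have $\mu_j=0$.

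Let $z$ lie in $K(1+c\Sec_K)$ at the complex place and in $[1,2]$ at the real places, and put $\zeta=\sqrt{z/K}$ at the complex place. If $\xi$ moves the base point by a distance $\varrho$, then the complex factor of the function above is
$$\exp\Big(-2\pi\big((\zeta'^2+K^2\zeta''^2)\cosh^2\tfrac\varrho2+(\zeta''^2+K^2\zeta'^2)\sinh^2\tfrac\varrho2\big)\Big).$$
It is positive and concentrated on $\varrho\ll1/K$. The spherical function is $1+O((1+|t_j|)^2\varrho^2)$. Hence $h_j(z)\gg K^{-2}$ when $1+|t_j|\le cK$. Our set of $z$ has volume $\asymp K$, so for a smooth cutoff $0\le\chi\le1$ adapted to it,
\begin{equation}\label{hnorm}
\int\chi|h_j|^2\gg K^{-3}.
\end{equation}

Now let $y\to0$ through positive real numbers. The closed horospheres equidistribute, so $\sum_m|\Theta_m(a(y))|^2$ tends to a fixed multiple of $\|\Theta\|^2$. We keep only the $m$ considered above, insert the weight $\chi(my^2)$ and open the square in \eqref{pretrace}. The rapid decay of $h_j$ in $t_j$, together with the Rankin--Selberg bound, allows us to take the limit term by term.

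We use the Jacquet--Langlands correspondence and Rankin--Selberg theory. The term $(j,k)$ tends to zero unless $\pi_k$ is a twist of $\pi_j$. In that case the twisting character is quadratic and unramified at the primes not dividing $\mathfrak{f}$. Then $|u_k|=|u_j|$, $h_k=h_j$ and $\lambda_k(m)=\lambda_j(m)$, so the term is nonnegative. The term $(j,j)$ has limit
$$\gg|\mu_j|^2L(\sym^2\pi_j,1)\int\chi|h_j|^2.$$
Finally, $L(\sym^2\pi_j,1)\gg(1+|t_j|)^{-\epsilon}$ by the Hoffstein--Lockhart bound (see \cite{HL}, \cite{Ban}). By \eqref{hnorm},
$$\|\Theta\|^2\gg K^{-3-\epsilon}\sum_{1+|t_j|\le cK}|\mu_j|^2.$$
Comparing this with \eqref{Thetaupper} for $K=(1+T)/c$ gives \eqref{QVgoal}.\qed

\begin{thebibliography}{99}

\bibitem{BCCFL} O. Balkanova, D. Chatzakos, G. Cherubini, D. Frolenkov and N. Laaksonen, \emph{Prime geodesic theorem in the 3-dimensional hyperbolic space}, Trans. Amer. Math. Soc. 372 (2019).

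\bibitem{BF1} O. Balkanova and D. Frolenkov, \emph{Hybrid subconvexity for Maass form symmetric-square $L$-functions}, arXiv preprint, 2024.

\bibitem{BF2} O. Balkanova and D. Frolenkov, \emph{The second moment of symmetric square $L$-functions over Gaussian integers}, arXiv:2008.13399.

\bibitem{Ban} W. D. Banks, \emph{Twisted symmetric-square $L$-functions and the nonexistence of Siegel zeros on $GL(3)$}, Duke Math. J. 87 (1997).

\bibitem{BR} J. Bernstein and A. Reznikov, \emph{Analytic continuation of representations and estimates of automorphic forms}, Ann. of Math. 150 (1999).

\bibitem{BB} V. Blomer and F. Brumley, \emph{On the Ramanujan conjecture over number fields}, Ann. of Math. 174 (2011).

\bibitem{Cas} J. W. S. Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.

\bibitem{GJ} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $GL(2)$ and $GL(3)$}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).

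\bibitem{HB} D. R. Heath-Brown, \emph{A mean value estimate for real character sums}, Acta Arith. 72 (1995).

\bibitem{HL} J. Hoffstein and P. Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, Ann. of Math. 140 (1994).

\bibitem{JN} S. Jana and P. D. Nelson, \emph{Analytic newvectors for $GL_n(\R)$}, arXiv:1911.01880.

\bibitem{KY} R. Khan and M. P. Young, \emph{Moments and hybrid subconvexity for symmetric-square $L$-functions}, arXiv:2009.08419.

\bibitem{Koy} S. Koyama, \emph{Prime geodesic theorem for the Picard manifold under the mean-Lindel\"of hypothesis}, Forum Math. 13 (2001).

\bibitem{LQ} C. Li and Z. Qi, \emph{Mean Lindel\"of hypothesis and prime geodesic theorem on Bianchi manifolds}, arXiv:2609.16181.

\bibitem{Li} X. Li, \emph{Upper bounds on $L$-functions at the edge of the critical strip}, Int. Math. Res. Not. (2010).

\bibitem{LS} W. Luo and P. Sarnak, \emph{Quantum ergodicity of eigenfunctions on $PSL_2(\mathbb{Z})\backslash\mathbb{H}^2$}, Publ. Math. IH\'ES 81 (1995).

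\bibitem{MV} P. Michel and A. Venkatesh, \emph{The subconvexity problem for $GL_2$}, Publ. Math. IH\'ES 111 (2010).

\bibitem{MW} C. M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge University Press, 1995.

\bibitem{N1} P. D. Nelson, \emph{Quantum variance on quaternion algebras, I}, arXiv:1601.02526.

\bibitem{N2} P. D. Nelson, \emph{The spectral decomposition of $|\theta|^2$}, arXiv:1601.02529.

\bibitem{N3} P. D. Nelson, \emph{Bounds for twisted symmetric square $L$-functions via half-integral weight periods}, arXiv:1912.06004.

\bibitem{Qi} Z. Qi, \emph{Symmetric square large sieve for $PSL_2(\mathbb{Z}[i])\backslash PSL_2(\C)$ and prime geodesic theorem for $PSL_2(\mathbb{Z}[i])\backslash\mathbb{H}^3$}, arXiv:2407.17959.

\bibitem{Sh} G. Shimura, \emph{On the holomorphy of certain Dirichlet series}, Proc. London Math. Soc. 31 (1975).

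\end{thebibliography}

\end{document}
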